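# Dispersing billiards are exponentially mixing in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the collision map of every dispersing billiard on a flat torus with disjoint, positively curved $C^3$ scatterers is ergodic and has exponential decay of correlations. The dimension is arbitrary, the horizon may be finite or infinite, and nothing is assumed about the complexity of the singularities. As a consequence, every finite-horizon periodic Lorentz gas in $\mathbb R^d$ converges under diffusive scaling to a nondegenerate Brownian motion.

## 1. Introduction

### Results

Let $d\ge2$ and let $\mathcal L\subset\mathbb R^d$ be a lattice. A *dispersing billiard* is a nonempty $\mathcal L$-periodic family of pairwise disjoint compact convex bodies, called *scatterers*. There are finitely many modulo $\mathcal L$, and their boundaries are $C^3$ with positive definite second fundamental form. Write $\nu(q)$ for the outer unit normal, and put
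$$M=\{x=(q,v): q\text{ on the boundary of a scatterer},\ |v|=1,\ c(x):=\langle v,\nu(q)\rangle>0\}/\mathcal L .$$
The collision map $T:M\to M$ preserves the probability measure $\mu$ proportional to $c\,dq\,dv$. A tangential contact does not change the velocity, and we do not count it as a collision. The horizon is *finite* if the flights between collisions have bounded length.

The *itinerary* of $x$ is the sequence $(\omega_k)_{k\in\mathbb Z}$ of scatterers hit by a lift of its orbit, taken modulo simultaneous lattice translation. The collision points are $q_k\in\partial\omega_k$. For $0<\eta\le1$, let $\|f\|_\eta$ be the least $C\ge\sup|f|$ such that
$$|f(x)-f(x')|\le C\big(|q_0-q_0'|+|q_1-q_1'|+e^{-s}\big)^\eta$$
whenever $s\geq1$ and the itineraries of $x,x'$ agree on $[-s,s]$. This norm is finite for $\eta$-Hölder functions on $M$. If the horizon is finite, it is also finite for the flight vector.

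**Theorem A.** *For every dispersing billiard, $(T,\mu)$ is ergodic and mixing. For each $\eta\in(0,1]$ there are $C$ and $\theta<1$ such that*
$$\Big|\int f\cdot g\circ T^n\,d\mu-\int f\,d\mu\int g\,d\mu\Big|\le C\theta^n\|f\|_\eta\|g\|_\eta\qquad(n\ge0).$$
*Vector-valued observables of finite norm satisfy the functional central limit theorem.*

**Theorem B.** *Suppose the horizon is finite. Let $q(t)\in\mathbb R^d$ be the position at time $t$ of a particle that starts in a fixed fundamental domain with distribution $\mu$. As $S\to\infty$, the process $(S^{-1/2}q(St))_{0\le t\le1}$ converges in law to a Brownian motion with positive definite covariance.*

We do not treat corner points, mixing rates for the flow, or limit laws for the unbounded displacement in infinite horizon.

### Previous results

For $d=2$ both theorems are classical. Ergodicity is due to Sinai [Si], the limit theorems to Bunimovich, Sinai and Chernov [BS, BSC], and exponential mixing to Young [Y1] and Chernov [C2]. Planar tables with corners at first required a hypothesis on *complexity*, the number of smoothness domains of $T^n$ that can meet at a point. De Simoi and Tóth [DT] removed it in finite horizon. Brown and Nándori [BN] removed it for an open and dense class of tables with infinite horizon.

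For $d\ge3$, the foundational work is that of Sinai and Chernov on ergodicity [SC], and of Chernov on stretched exponential mixing and diffusion in finite horizon [C1]. It predates the discovery by Bálint, Chernov, Szász and Tóth that the singularities are less regular than had been assumed [BCST1, BCST2]. The best results since then are the following.

* Ergodicity holds for algebraic scatterers [BCST1].
* For general smooth scatterers, ergodicity (Bachurin, Bálint and Tóth [BBT]) and exponential mixing (Bálint and Tóth [BT1]) hold if the horizon is finite **and** the complexity grows more slowly than the minimal expansion.

Complexity can grow exponentially [BT2], and the complexity hypothesis has not been verified for any table with $d\ge3$; see [Sz, Problem 2] and [Ex, §1.2]. Thus exponential mixing was not known for a single dispersing billiard in dimension three or more. Ergodicity of all finite-horizon dispersing billiards is Open Problem 3 in [De].

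Theorem A answers both questions and also covers infinite horizon. Theorem B applies, for example, to the explicit three-dimensional table of [Es].

### Method

We do not follow the shapes of unstable manifolds. Each itinerary receives a weight that bounds the measure of its cylinder. Itineraries with much grazing have exponentially small total weight. The others are compared with *ghost* orbits, which may pass through scatterers. The ghost cylinders have nearly the expected volume and overlap only subexponentially (§5). This gives a Markov structure with exponential tails (§§6–7). Finally, the ergodic components have locally finite perimeter, and hyperbolicity forces that perimeter to vanish (§8).

Several ideas come from earlier work:

* discounting nearly grazing branches instead of counting them [DT, BN];
* weighted sums over cylinders [BD], and towers obtained from a pressure gap [Cl];
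* the monotone quadratic form [LW] and the determinant formula [MM];
* the CAT(0) unfolding of a billiard [BFK];
* the disjointness trick in the tail bound of [SC], and the growth of invariant hypersurfaces [CS].

The general theorems we use are stated where they are needed.

**Notation.** Put $m=d-1$. Constants $C$ and $\theta<1$ may change from line to line, and $\asymp$ means comparable up to such a constant.

## 2. Free flights

Let $\tau_*>0$ be the least distance between distinct scatterers. Fix $\kappa>0$ such that the second fundamental form satisfies $\mathrm{II}\ge\kappa$ and
$$\langle\nu(q),q-q'\rangle\ge\tfrac\kappa2|q-q'|^2\qquad(q\in\partial B,\ q'\in B)\tag{2.1}$$
for every scatterer $B$. The *depth* of a point of $B$ is its distance to $\partial B$. Every boundary point is touched from inside by a ball of a fixed radius $r_*$. Hence a line crossing $\partial B$ with cosine $c$ reaches depth at least $r_*c^2/2$, at distance $r_*c$ from the crossing.

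The *clearance* $\ell$ of a segment from $q\in B$ to $q'\in B'$ is the distance from $B\cup[q,q']\cup B'$ to the other scatterers. Let $\ell(x)$ be the clearance of the flight starting at $x$, and put $\rho=\min(c,\ell)$. On the open set $\{\ell>0\}$, the map $T$ is a local diffeomorphism.

**Lemma 2.1.**

(a) *All flights are finite, so $T$ is a bijection. A flight with cosine $c$ at either end has length at most $Cc^{-2d}$.*

(b) *There are finitely many linear hyperplanes such that every flight vector lies within distance $C$ of one of them.*

(c) *For $0<h\le1$, the oriented lines that come within $h$ of a given scatterer, but reach depth at most $h$ in it, have measure at most $Ch$. Moreover, $\mu(\rho\le h)\le Ch$.*

*Proof.* (a) The point $q-r_*cv$ has depth at least $h=r_*c^2/2$. By the pigeonhole principle, some $t\in[r_*,Ch^{-d}]$ satisfies $\operatorname{dist}(tv,\mathcal L)<h$. Then $q+(t-r_*c)v$ is interior to a scatterer. For the other end, reverse time.

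(b) There is a real trigonometric polynomial $g$ on $\mathbb R^d/\mathcal L$ with positive mean and with $g\le0$ outside the interiors of the scatterers. To obtain it, approximate a bump function minus a small constant. Averaging $g$ along a flight with vector $u$ gives
$$\hat g(0)\le\sum_{k\ne0}\frac{|\hat g(k)|}{\pi|\langle k,u\rangle|}.$$
So $|\langle k,u\rangle|\le C$ for one of the finitely many nonzero frequencies $k$.

(c) Dilate $B$ about an interior point. For small $h$, the lines in question meet $(1+Ch)B$ and miss $(1-Ch)B$. The measure of the lines meeting $tB$ is proportional to $t^m$. This proves the first claim.

The measure $c\,dq\,dv$ is the standard measure on oriented lines. Suppose a flight passes within $h<\tau_*$ of a third scatterer $B$. Its line meets the $h$-neighbourhood of $B$ in an interval, and this interval lies inside the flight because it contains neither endpoint. So the line determines the flight and misses the interior of $B$. Summing over $B$ modulo $\mathcal L$ gives $\mu(\ell\le h)\le Ch$. Also $\mu(c\le h)\le Ch^2$. ∎

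## 3. Chains

From now on an itinerary is any finite or infinite sequence of scatterers with $\omega_k\ne\omega_{k+1}$, modulo translation. A finite itinerary is also called a *word*. For points $q_k\in\omega_k$, write $q_{k+1}-q_k=\tau_kv_k$ with $|v_k|=1$ and $\tau_k\geq\tau_*$. These points form a *chain* if, at every interior index,
$$\langle v_k-v_{k-1},q-q_k\rangle\le0\quad\text{for all }q\in\omega_k.$$
By convexity, finite chains are exactly the minimizers of $\sum\tau_k$ with given endpoints. So they exist for every word and every choice of endpoints. By compactness, every infinite itinerary also has a chain.

Put $c_k=|v_k-v_{k-1}|/2$. If $c_k>0$, then $q_k\in\partial\omega_k$ and $v_k-v_{k-1}=2c_k\nu(q_k)$, which is a specular reflection with cosine $c_k$. Let $\ell_k$ be the clearance of $[q_k,q_{k+1}]$ and let $\rho_k=\min(c_k,\ell_k)$. **A bi-infinite chain with all $\rho_k>0$ is a billiard orbit.**

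Define the *bending* of a chain by
$$\beta(i,j)=\sum_{i<k<j}c_k^2 .$$
For two chains with the same itinerary, let $\Delta$ denote differences, and put
$$Q_k=\langle\Delta q_k,\Delta v_k\rangle,\qquad Q_k^-=\langle\Delta q_k,\Delta v_{k-1}\rangle,\qquad E_k=c_k|\Delta q_k|^2+|\Delta v_{k-1}|^2+|\Delta v_k|^2 .$$
Here $c_k$ and $\beta$ refer to the first chain. Primes refer to the second.

**Lemma 3.1.** *There is $\lambda>0$ such that the following holds. Take two chains with the same itinerary on $[a,b]$, and let $\delta=\max(|\Delta q_a|,|\Delta q_b|)$. Then, wherever the terms are defined,*
$$Q_k-Q_k^-\ge\kappa c_k|\Delta q_k|^2,\qquad Q_{k+1}^--Q_k\ge\tau_*|\Delta v_k|^2,\tag{3.1}$$
$$|Q_a|+|Q_b^-|+\sum_{a<k<b}E_k\le C\delta^2\le C,\tag{3.2}$$
$$-|Q_a|e^{-\lambda\beta(a,k)}\le Q_k^-\le|Q_b^-|e^{-\lambda\beta(k-1,b)},\tag{3.3}$$
$$E_k\le C|Q_a|e^{-\lambda\beta(a,k)}+C|Q_b^-|e^{-\lambda\beta(k,b)},\tag{3.4}$$
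$$|\Delta c_k|\le E_k^{1/2},\qquad\big|\beta(a,b)^{1/2}-\beta'(a,b)^{1/2}\big|\le C,\tag{3.5}$$
$$|\Delta\ell_k|\le\delta.\tag{3.6}$$

*Proof.* The first inequality in (3.1) follows from the reflection law and (2.1). The second follows from
$$\langle\tau v-\tau'v',v-v'\rangle=\tfrac12(\tau+\tau')|v-v'|^2.$$
Summing (3.1) gives $\tau_*\max|\Delta v_k|^2\le Q_b^--Q_a\le2\delta\max|\Delta v_k|$. Hence $|\Delta v_k|\le C\delta$, and (3.2) follows.

Let $h=2\sqrt{\kappa\tau_*}$ and $\lambda=\log(1+h)$, so that $1+h\sqrt c\ge e^{\lambda c^2}$ on $[0,1]$. By (3.1),
$$Q_k^-\le Q_k\le Q_{k+1}^-,\qquad Q_{k+1}^--Q_k^-\ge h\sqrt{c_k}\,|Q_k|.$$
Thus $Q_{k+1}^-\ge e^{\lambda c_k^2}Q_k^-$ if $Q_k^-\ge0$, and $|Q_k^-|\ge e^{\lambda c_k^2}|Q_{k+1}^-|$ if $Q_{k+1}^-\le0$. This proves (3.3). Then (3.4) follows from $E_k\le C(Q_{k+1}^--Q_{k-1})$. The first part of (3.5) is immediate. The second follows from (3.2) and the triangle inequality in $\ell^2$.

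For (3.6), take copies $X_a,\dots,X_{b-1}$ of $\mathbb R^d$ and glue $X_{k-1}$ to $X_k$ along $\omega_k$. Gluing CAT(0) spaces along complete convex subsets gives a CAT(0) space, and in such a space the distance between two constant-speed geodesics is convex [BH, II.11.1 and II.2.2]. Each chain, with its $k$th segment drawn in $X_k$, is a geodesic because it minimizes length. So every point of one chain lies within $\delta$ of the other chain in the glued space.

A path leaving $X_k$ passes through $\omega_k\cup\omega_{k+1}$. Hence the two sets $\omega_k\cup[q_k,q_{k+1}]\cup\omega_{k+1}$ are within Hausdorff distance $\delta$ of each other. ∎

## 4. Ghosts and their weights

A *ghost* on $[a,b]$ is a chain whose points all lie on the boundaries and whose cosines are all positive. This includes the end cosines $c_a=\langle v_a,\nu(q_a)\rangle$ and $c_b=-\langle v_{b-1},\nu(q_b)\rangle$. Its segments may cross other scatterers. Every billiard orbit segment is a ghost.

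For a fixed itinerary, a ghost is determined by any one of its states $(q_k,v_k)\in M$. Passing from one state to the next preserves $\mu$, since it is a billiard map with the other scatterers removed.

Let $P_k$ be the orthogonal projection onto $v_k^\perp$. For $\xi_k\in T_{q_k}\partial\omega_k$, set
$$\mathcal H(\xi)=\sum_{a\le k<b}\frac{|P_k(\xi_{k+1}-\xi_k)|^2}{\tau_k}+\sum_{a<k<b}2c_k\,\mathrm{II}(\xi_k,\xi_k).$$
Its restriction $H$ to $\xi_a=\xi_b=0$ is the Hessian of the length with fixed endpoints. The matrix $H$ is block tridiagonal, and
$$\operatorname{diag}(2\kappa c_k)\le H\le C.\tag{4.1}$$
Schur complements of $H$ satisfy the same bounds. Define the *weight*
$$D=D_{[a,b]}=\frac1{\det H}\prod_{a\le k<b}\frac{c_kc_{k+1}}{\tau_k^m},$$
where an empty determinant equals $1$.

Minimizing $\mathcal H$ over the interior variables gives a nonnegative form
$$\langle U\xi_a,\xi_a\rangle+2\langle V\xi_b,\xi_a\rangle+\langle U'\xi_b,\xi_b\rangle.$$
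By the implicit function theorem, the minimizers are the infinitesimal variations through ghosts. The variation of $v_a$ is $\dot v_a=P_a(\xi_{a+1}-\xi_a)/\tau_a$. Differentiating the minimized form in $\xi_a$ therefore gives
$$\operatorname{proj}_{T_{q_a}\partial\omega_a}\dot v_a=-U\xi_a-V\xi_b,\qquad U\ge0.\tag{4.2}$$

**Lemma 4.1.**

(a) *We have $|\det V|=D$ and $\|V\|\le Ce^{-\lambda\beta(a,b)/2}$.*

(b) *On the ghosts with a given itinerary, $(q_a,q_b)$ are injective coordinates, and $c\,dq\,dv=D\,dq_a\,dq_b$.*

(c) *If a ghost is split at a set $I$ of interior indices into pieces of weights $D_i$, then*
$$C^{-|I|}\prod_iD_i\le D\le\prod_{k\in I}(2\kappa c_k)^{-m}\prod_iD_i.$$

(d) *Two ghosts with the same itinerary satisfy*
$$|\log(D/D')|\le C\sum_{|i-k|\le1}\frac{|\Delta q_i|}{\min(c_k,c_k')}.$$

*Proof.* (a) The $(k,k+1)$ block $G_k$ of $\mathcal H$ represents the bilinear form $-\tau_k^{-1}\langle P_k\xi_k,P_k\xi_{k+1}\rangle$. So $|\det G_k|=c_kc_{k+1}\tau_k^{-m}$. Let $S_k$ be the pivots in the block Gaussian elimination of $H$ from the left. Then
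$$\det H=\prod_k\det S_k,\qquad V=\pm G_aS_{a+1}^{-1}G_{a+1}\cdots S_{b-1}^{-1}G_{b-1}.$$
Hence $|\det V|=D$. For the norm bound, fix $q_a$, vary $q_b$, and differentiate (3.2) and (3.4) at $k=a+1$. The case $b=a+1$ is trivial.

(b) Injectivity follows from (3.2). For fixed $q_a$, the measure $c_a\,dv_a$ is Lebesgue measure for the projection of $v_a$ to the tangent plane. Now use (4.2) and (a).

(c) The determinant of $H$ is the product of the determinants for the pieces and the determinant of the Schur complement on $I$. Apply (4.1).

(d) Identify corresponding tangent planes by rotations within $C|\Delta q_k|$ of the identity. The cosines, the numbers $\log\tau_k$ and the blocks of $H$ are uniformly Lipschitz in the points on which they depend. Let $H_t=(1-t)H+tH'$ and $\underline c_k=\min(c_k,c_k')$. By (4.1), the $(i,k)$ block of $H_t^{-1}$ has norm at most $C(\underline c_i\underline c_k)^{-1/2}$. Integrate the identity $\frac d{dt}\log\det H_t=\operatorname{tr}\big(H_t^{-1}(H'-H)\big)$. ∎

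## 5. Weighted sums over itineraries

For a nonnegative function $F$ of billiard orbit segments on $[0,n]$, define
$$Z_n[F]=\sum_\omega\ \sup\{D(x)F(x):x\text{ is an orbit segment with itinerary }\omega\}.$$
Put $Z_n=Z_n[1]$. An event in the brackets stands for its indicator. The functional $Z_n[\cdot]$ is subadditive and satisfies Hölder's inequality. By Lemma 4.1(b),
$$\int F\,d\mu\le CZ_n[F].\tag{5.1}$$
In particular $Z_n\ge C^{-1}$. We measure grazing by
$$R_k=\log\frac1{c_k},\qquad\Sigma=\sum_{k=0}^nR_k,\qquad\Gamma_L=\sum_{k=0}^nR_k1_{\{R_k>L\}}.$$

**Proposition 5.1.** *There is $A\ge1$ such that $Z_n[e^{3\Sigma/4}]\le e^{An}$ for all $n\ge1$.*

*Proof.* Let $t_k=\tau_0+\dots+\tau_{k-1}$ and $J_0=\tau_0^m$. For $0<k<n$, put
$$b_k=\min_{0\le j<k}\Big(\frac1{t_k-t_j}+\sum_{j<i\le k}c_i\Big),\qquad J_k=\tau_k(1+\tau_kb_k)^{m-1}.$$

*Step 1: the weight.* The number $\langle S_k\xi_k,\xi_k\rangle$ is the minimum of the form $H$ over $\xi_1,\dots,\xi_{k-1}$, with $\xi_i=0$ for $i>k$. Put $s_i=|P_i\xi_i|$. By the reflection law, also $s_i=|P_{i-1}\xi_i|$. So the form is at least
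$$\sum_{i<k}\frac{(s_{i+1}-s_i)^2}{\tau_i}+2\kappa\sum_{0<i\le k}c_is_i^2+\frac{s_k^2}{\tau_k},\qquad s_0=0.$$
Take the last $j<k$ with $s_j\le s_k/2$, and apply Cauchy–Schwarz to the terms $j\le i<k$ of the first sum. This gives the lower bound $C^{-1}s_k^2(b_k+1/\tau_k)$.

We have $s_k=|\xi_k|$ on a subspace of dimension at least $m-1$, and $S_k\ge2\kappa c_k$ on the whole space. By the min–max principle, $\det S_k\ge C^{-1}c_k(b_k+1/\tau_k)^{m-1}$. Hence
$$D\le C^n\prod_{k=0}^nc_k\Big/\prod_{k=0}^{n-1}J_k.\tag{5.2}$$

*Step 2: the count.* Divide orbit segments into classes by prescribing a dyadic interval for each $c_k$ and each $\tau_k$. Within a class, $J_k$ and each expression in the minimum defining $b_k$ vary by bounded factors. We claim that a class contains at most $C^n\prod J_k$ itineraries.

By Lemma 2.1(b), there are at most $CJ_0$ choices of $(\omega_0,\omega_1)$. Suppose $\omega_0,\dots,\omega_k$ are given. Take $j$ realizing $b_k$ for one member of the class, and fix $p_j\in\omega_j$ and $p_k\in\omega_k$. We have $q_k-q_j=\sum_{j\le i<k}\tau_iv_i$, and $|v_k-v_i|\le2\sum_{j<l\le k}c_l$ for these $i$. Therefore every member with the given initial word satisfies
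$$\Big|v_k-\frac{p_k-p_j}{t_k-t_j}\Big|\le Cb_k.$$
So the next flight vector lies within $C\tau_kb_k$ of a fixed line. It also lies within $C$ of one of the hyperplanes in Lemma 2.1(b). Projecting to that hyperplane and comparing volumes leaves at most $C\tau_k(1+\tau_kb_k)^{m-1}$ choices of $\omega_{k+1}$. This proves the claim.

*Step 3: summation.* By (5.2), a class contributes at most $C^n\prod c_k^{1/4}$. By Lemma 2.1(a), there are at most $C(1+i)$ dyadic intervals for $\tau_k$ when $c_k\asymp2^{-i}$. Since $\sum_i(1+i)2^{-i/4}<\infty$, the proposition follows. ∎

With $K=2(A+1)$ we obtain
$$Z_n[\Sigma>Kn]\le e^{-n}.\tag{5.3}$$

Call an orbit segment on $[0,n]$ *$(\varepsilon,L)$-tame* if $\Gamma_L\le\varepsilon n$. When $n\ge L/\varepsilon$, all its cosines are at least $e^{-\varepsilon n}$. The next lemma is a converse to (5.1), and it replaces the complexity hypothesis.

**Lemma 5.2 (packing).** *There is a function $\chi$ with $\chi(\varepsilon)\to0$ as $\varepsilon\to0$ such that the following holds for $L\ge1$ and $n\ge n_0(\varepsilon,L)$. Let $\mathcal F$ be a family of $(\varepsilon,L)$-tame orbit segments on $[0,n]$ with distinct itineraries. Fix $0\le j<n$, and let $G\subset M$ be the set of states at time $j$ of all ghosts with these itineraries. Then*
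$$\sum_{x\in\mathcal F}D(x)\le e^{\chi(\varepsilon)n}\mu(G).$$

*Proof.* Let $\delta=e^{-3\varepsilon n}$. Move the two endpoints of $x\in\mathcal F$ along their boundaries by at most $\delta$, and take a chain with the same itinerary and the new endpoints. By (3.2),
$$|\Delta v_k|\le C\delta,\qquad|\Delta q_k|\le\delta_1:=C\delta e^{\varepsilon n/2}.$$
For large $n$ this chain is a ghost with $c_k'\ge c_k/2$. Lemma 4.1(d) gives $|\log(D/D')|\le Cn\delta_1e^{\varepsilon n}\le1$. By Lemma 4.1(b), the states of these ghosts at time $j$ form a set $G(x)\subset G$ with
$$\mu(G(x))\ge C^{-1}e^{-6m\varepsilon n}D(x).\tag{5.4}$$

We now bound the number of sets $G(x)$ that contain a given $y\in M$. Label $x$ by the integers $l_k=\lceil R_k\rceil1_{\{R_k>L\}}$. Their sum is at most $2\varepsilon n$. Given $y$ and the labels, we reconstruct the ghost forward in time. Suppose its state at time $k$ is known.

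* If $l_{k+1}=0$, then $\omega_{k+1}$ is determined: it is the first scatterer in which the outgoing ray reaches depth greater than $\delta_1$. Indeed, the ghost segment lies within $\delta_1$ of a true flight, so it reaches depth at most $\delta_1$. Its continuation into $\omega_{k+1}$ reaches depth at least $r_*e^{-2L}/8>\delta_1$.
* If $l_{k+1}>0$, then Lemma 2.1(a) leaves at most $e^{Cl_{k+1}}$ choices of $\omega_{k+1}$.

In either case $\omega_{k+1}$ determines the next state. The same procedure works backward in time. So $y$ lies in at most
$$\binom{n+1+\lfloor2\varepsilon n\rfloor}{n+1}e^{C\varepsilon n}$$
of the sets $G(x)$. Summing (5.4) proves the lemma. ∎

**Proposition 5.3.** *We have $Z_n=e^{o(n)}$. For every $\varepsilon>0$ there is $L=L(\varepsilon)\geq1$ such that $Z_n[\Gamma_L>\varepsilon n]\le e^{-\varepsilon n/8}$ for all large $n$.*

*Proof.* Let $P=\limsup\frac1n\log Z_n\in[0,A]$. Fix an integer $p\ge4m$. Put $L=4Ap$ and $F=e^{\Gamma_L/4+m\Sigma/p}$, so that $F\le e^{\Sigma/2}$.

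Every orbit segment has a residue class modulo $p$ on which the $R_k$ sum to at most $\Sigma/p$. Split it at the interior indices in that class. By Lemma 4.1(c), this costs a factor of at most $C^{n/p+1}e^{m\Sigma/p}$. Summing over residue classes and itineraries gives
$$Z_n[e^{\Gamma_L/4}]\le C_p\,(CZ_p[F])^{n/p},$$
where $C$ does not depend on $p$.

If $\Gamma_L>0$ then $\Sigma>L$. Hence $F\le e^{m\Sigma/p}+e^{-L/4}e^{3\Sigma/4}$. Hölder's inequality with $s=4m/(3p)$ and Proposition 5.1 give
$$Z_p[F]\le Z_p^{1-s}e^{Aps}+1\le CZ_p.$$
Choose $p$ so large that $\frac1p\log(CZ_p)<P+\varepsilon/8$. Then, for large $n$,
$$Z_n[\Gamma_L>\varepsilon n]\le e^{(P-\varepsilon/8)n}.$$

Lemma 5.2 bounds the tame part, so $Z_n\le e^{(P-\varepsilon/8)n}+e^{\chi(\varepsilon)n}$. This forces $P\le\chi(\varepsilon)$ for every $\varepsilon$. Hence $P=0$, and both claims follow. ∎

## 6. Safe words and cuts

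Set $\gamma=e^{-16K}/2$ and $\alpha=\lambda\gamma/100$. Suppose an orbit segment on $[-r,r]$, with $r\ge8$, has $\Sigma\le2Kr$. Then at most $r/4$ of its indices have $R_k>8K$, and so
$$\beta(-r,0)\ge\gamma r,\qquad\beta(1,r)\ge\gamma r.\tag{6.1}$$

A word on $[-r,r]$, $r\geq1$, is *safe* if **every** chain with this itinerary satisfies
$$\rho_0\ge e^{-\alpha r}\quad\text{and}\quad\beta(-r,r)\ge\gamma r.$$

**Proposition 6.1.** *There is $a>0$ such that $Z_{2r}[\text{the word is unsafe}]\le e^{-2ar}$ for all large $r$.*

*Proof.* Put $n=2r$, and take $\varepsilon\le\alpha/4$ and $L=L(\varepsilon)$. By (5.3) and Proposition 5.3, it suffices to treat tame orbit segments with $\Sigma\le Kn$.

Compare such a segment with any chain having the same itinerary. By (6.1) and (3.5), the chain has bending at least $\gamma r$ when $r$ is large. By (3.4), $E_0+E_1\le Ce^{-100\alpha r}$. Since $c_0,c_1\ge e^{-\alpha r/2}$, for large $r$ we get
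$$|\Delta q_0|+|\Delta q_1|+|\Delta c_0|\le e^{-2\alpha r}.$$
So the word can be unsafe only because some chain has $\ell_0<e^{-\alpha r}$.

In that case put $h=3e^{-\alpha r}$. The central segment of every ghost with this itinerary passes within $h$ of a third scatterer. It reaches depth at most $h$ there, because it is close to a true flight. As in the proof of Lemma 2.1(c), the same holds for its whole line. By Lemma 2.1(a), there are at most $Ce^{2d^2\varepsilon n}$ possibilities for that scatterer. So the central states of all these ghosts form a set of measure at most $Ce^{2d^2\varepsilon n-\alpha r}$.

Apply Lemma 5.2, with $\varepsilon$ so small that $\chi(\varepsilon)+2d^2\varepsilon<\alpha/4$. ∎

For a bi-infinite itinerary, let $r_j\in[1,\infty]$ be the least $r$ for which the word on $[j-r,j+r]$ is safe. Given an integer $N$, call $t\in\mathbb Z$ a *cut* if
$$r_j\le N+|j-t|\qquad\text{for all }j\in\mathbb Z.$$

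We will use the following elementary fact. A finite cover of an interval $I$ by closed intervals has a disjoint subfamily of total length at least $|I|/2$.

**Proposition 6.2.** *If $N$ is large enough, then $\mu(\text{no cut in }[0,n])\le C\theta^n$.*

*Proof.* If $t$ is not a cut, some window of radius $N+|j-t|$ centred at $j$ is unsafe, and this window contains $[t-1,t+1]$. By Proposition 6.1, the probability that an unsafe window of radius at least $n$ meets $[0,n]$ is at most $C\sum_{r\ge n}re^{-2ar}$.

Outside this event, the absence of cuts gives disjoint unsafe windows in $[-2n,3n]$, of radius at least $N$ and of total length at least $n/2$. They have at most $5n/N$ endpoints. By Proposition 5.3, we may assume that the orbit on $[-2n,3n]$ is $(\varepsilon,L(\varepsilon))$-tame.

Fix the positions of the windows and split the orbit at their endpoints. By Lemma 4.1(c), this costs at most $(Ce^{mL})^{5n/N}e^{5m\varepsilon n}$. A window of length $l$ contributes at most $e^{-al}$. A gap of length $l$ contributes $Z_l\le C_\varepsilon e^{\varepsilon l}$. So the probability for these positions is at most
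$$C_\varepsilon^{1+n/N}\exp\big(-an/2+5(m+1)\varepsilon n\big).$$
There are at most $\sum_{i\le5n/N}\binom{5n+1}i$ choices of positions. Choose first $\varepsilon$ small and then $N$ large. ∎

Fix such an $N$. From now on constants may depend on it.

## 7. The Markov structure

### Coding

Let $\Omega$ be the set of itineraries whose cuts are unbounded in both directions. By Proposition 6.2, almost every orbit has its itinerary in $\Omega$.

Consider a chain with itinerary in $\Omega$, and let $t$ be a cut. Then
$$\rho_j\ge e^{-\alpha(N+|j-t|)},\qquad\min\big(\beta(t,t+n),\beta(t-n,t)\big)\ge\gamma n/8-C.\tag{7.1}$$
The first bound follows from the definitions. For the second, the safe windows $[j-r_j,j+r_j]$ with $t\le j\le t+n/2$ lie in $[t-N,t+n+N]$. A disjoint subfamily has $\sum r_j\ge n/8-1$, and each window contributes bending at least $\gamma r_j$. The backward bound is symmetric.

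By (7.1) the chain is a billiard orbit, and by (3.4) it is the only chain with this itinerary. We identify elements of $\Omega$ with these orbits.

Suppose two such orbits have common cuts $s<t$ and the same itinerary on $[s,t]$. Put $u_k=\min(k-s,t-k)$. Then (3.4) and (7.1) give
$$|\Delta q_k|\le Ce^{-5\alpha u_k},\qquad\min(c_k,c_k')\ge C^{-1}e^{-\alpha u_k}\qquad(s\le k\le t).\tag{7.2}$$

The *marker* of a cut $t$ is the word on $[t-N,t+N]$. By (7.1) and Lemma 2.1(a), there are finitely many markers. Form a directed graph whose vertices are the markers. Its edges are the words on $[s-N,t+N]$, where $s<t$ are consecutive cuts of some element of $\Omega$. Such an edge leads from the marker of $s$ to the marker of $t$, and has *duration* $t-s$.

**Lemma 7.1.** *Gluing the edges of any bi-infinite path along their markers gives an element of $\Omega$ whose cuts are exactly the junctions.*

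*Proof.* If $s<t$ are cuts, then $r_j\le N+\min(j-s,t-j)$ for $s\le j\le t$. The corresponding windows lie in $[s-N,t+N]$. So these values $r_j$ are determined by the edge, and gluing does not change them. Hence all junctions are cuts.

A time $u$ between two cuts $s,t$ is a cut exactly when $r_j\le N+|j-u|$ for $s\le j\le t$, since the other inequalities hold automatically. This condition depends only on the edge, so no new cuts appear. ∎

For a finite path $\pi$, let $|\pi|$ be its duration. Let $[\pi]\subset M$ be the set of orbits in $\Omega$ that have a cut at time $0$ followed by $\pi$. Put $D(\pi)=\sup_{[\pi]}D_{[0,|\pi|]}$. By (7.2) and Lemma 4.1,
$$D_{[0,|\pi|]}\asymp D(\pi)\text{ on }[\pi],\qquad D(\pi\pi')\asymp D(\pi)D(\pi'),\qquad\mu[\pi]\le CD(\pi).\tag{7.3}$$

### The Gibbs property

For a marker $w$, let $\Lambda_w$ be the set of orbits with a cut at time $0$ marked by $w$. Suppose $\mu(\Lambda_w)>0$, and let $\mathcal A$ be the countable set of first-return loops at $w$. By Lemma 7.1 and Poincaré recurrence, the first-return map to $\Lambda_w$ is, modulo a null set, the full shift $\sigma$ on $\mathcal A^{\mathbb Z}$.

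Call a function on $\mathcal A^{\mathbb N}$ *regular* if it oscillates by at most $C\theta^k$ on each cylinder of length $k\ge1$. We use the following theorem [MU, Sa].

> If $\phi$ is regular and $\sum_{a\in\mathcal A}\sup_{[a]}e^\phi<\infty$, there are $P(\phi)\in\mathbb R$ and an ergodic invariant probability measure $\mathfrak m$ such that $\mathfrak m[a_0\dots a_{k-1}]\asymp\exp\big(\sum_{i<k}\phi\circ\sigma^i-kP(\phi)\big)$ on each cylinder. The logarithm of the Jacobian of $\sigma$ with respect to $\mathfrak m$ is regular.

We call $\mathfrak m$, and also its two-sided extension, a *Gibbs measure*.

**Proposition 7.2.** *The normalized restriction of $\mu$ to $\Lambda_w$ is a Gibbs measure. Moreover, $\mu[\pi]\asymp D(\pi)$ for all paths $\pi$ in the strongly connected component of $w$.*

*Proof. Step 1: a potential.* Let $s<s'<t'<t$ be cuts of one orbit. In the Hessian on $[s,t]$, eliminate all variables except $\xi_{s'}$ and $\xi_{t'}$. The Schur complement has the form $\begin{pmatrix}Y&V\\V^*&Y'\end{pmatrix}$, where $V$ is the operator in (4.2) for the segment $[s',t']$. Factoring the four determinants gives
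$$\frac{D_{[s,t']}D_{[s',t]}}{D_{[s,t]}D_{[s',t']}}=\frac{\det\begin{pmatrix}Y&V\\V^*&Y'\end{pmatrix}}{\det Y\,\det Y'}=\exp O(\theta^{t'-s'}).\tag{7.4}$$
The last step holds because the Schur complement has spectrum in $[C^{-1},C]$, and $\|V\|\le C\theta^{t'-s'}$ by Lemma 4.1(a) and (7.1).

For $\mathbf a\in\mathcal A^{\mathbb Z}$, let $t_i$ be the times of the visits to $w$, with $t_0=0$. Define
$$\psi_1=\log D_{[t_0,t_1]},\qquad\psi_k=\log\big(D_{[t_0,t_k]}/D_{[t_1,t_k]}\big)\quad(k\ge2).$$
By (7.3) and (7.4), $|\psi_{k+1}-\psi_k|\le C\theta^k$. Let $\phi=\lim\psi_k$. Then
$$\log D_{[t_0,t_k]}=\sum_{i<k}\psi_{k-i}\circ\sigma^i=\sum_{i<k}\phi\circ\sigma^i+O(1).\tag{7.5}$$

If two sequences agree on $[-k,2k]$, then (7.2) and Lemma 4.1(d) show that their values of $\psi_k$ differ by at most $C\theta^k$. The same then holds for $\phi$. If they agree at $0$, their values of $\phi$ differ by at most $C$.

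Let $\mathbf a^*$ be $\mathbf a$ with all negative coordinates replaced by one fixed letter. Sinai's function $u(\mathbf a)=\sum_{i\ge0}\big(\phi(\sigma^i\mathbf a)-\phi(\sigma^i\mathbf a^*)\big)$ is bounded, and $\phi-u+u\circ\sigma$ is a regular function of the nonnegative coordinates. Replace $\phi$ by this function. Then (7.5) still holds.

*Step 2: the pressure is at most zero.* Choose $C_1\geq1$ with $D(\pi\pi')\ge C_1^{-1}D(\pi)D(\pi')$. We claim that
$$\sum_{\pi\in\mathcal A^k}D(\pi)\le C_1\qquad(k\ge1).$$
Otherwise some finite subset of $\mathcal A^k$ has total weight greater than $C_1$. Concatenations of $j$ of its elements have duration $O(j)$, and their total weight grows exponentially in $j$. By the proof of Lemma 7.1, a loop $\pi$ at $w$ is determined by its itinerary on $[0,|\pi|]$. So this growth contradicts $Z_n=e^{o(n)}$.

Thus the Gibbs measure $\mathfrak m$ of $\phi$ exists, and $P(\phi)\le0$.

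*Step 3: identification.* For $\pi\in\mathcal A^k$, (7.3) and (7.5) give
$$\mu[\pi]\le CD(\pi)\le CD(\pi)e^{-kP(\phi)}\le C\,\mathfrak m[\pi].$$
So the shift-invariant measure $\mu|_{\Lambda_w}$ is absolutely continuous with respect to the ergodic measure $\mathfrak m$. The two are therefore proportional, and $\mu[\pi]\asymp D(\pi)$ for all loops at $w$.

Any path in the component of $w$ can be completed to a loop at $w$ by connecting paths taken from a fixed finite set. The last assertion follows from (7.3) and the invariance of $\mu$. ∎

## 8. Irreducibility and aperiodicity

By Poincaré recurrence, the markers of almost every orbit have positive measure and lie in a single strongly connected component $\mathcal C$. Let $p_{\mathcal C}$ be the greatest common divisor of the durations of the loops in $\mathcal C$. Assign phases $\operatorname{ph}(w)\in\mathbb Z/p_{\mathcal C}\mathbb Z$ to its vertices so that every path from $w$ to $w'$ has duration congruent to $\operatorname{ph}(w')-\operatorname{ph}(w)$. Define almost everywhere
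$$\Phi(x)=\big(\mathcal C,\ \operatorname{ph}(w)-t\big),$$
where $t$ is any cut of $x$ and $w$ is its marker. The function $\Phi$ takes finitely many values. Applying $T$ preserves the first coordinate and adds $1$ to the second.

**Proposition 8.1.** *The function $\Phi$ is constant almost everywhere. Thus one component $\mathcal C$ carries almost every orbit, and $p_{\mathcal C}=1$.*

The proof occupies this section.

### The level sets have locally finite perimeter

For $x,y$ on the same scatterer, let $[x,y]$ be the itinerary with the past of $x$ and the future of $y$.

**Lemma 8.2.** *The following holds for all $x,y$ in a set of full measure. If $[x,y]$ and $[y,x]$ both have chains with all $\rho_k>0$, then $\Phi(x)=\Phi(y)$.*

*Proof.* By Proposition 6.1, (5.3) and Borel–Cantelli, we may assume that $x$ and $y$ satisfy $r_j\le|j|$ for large $|j|$, and (6.1) for large $r$.

Let $z$ be the given chain for $[x,y]$, and fix $j$. By (3.5), every chain with the itinerary of $z$ on $[j-r,j+r]$ has bending at least $\gamma r-O(\sqrt r)$ on each side of $j$. By (3.4), its value of $\rho_j$ tends to $\rho_j(z)>0$ as $r\to\infty$, uniformly over such chains. So $r_j(z)<\infty$.

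For large $j>0$ we have $r_j(z)=r_j(y)\le j$ and $r_{-j}(z)=r_{-j}(x)\le j$. Hence all sufficiently late cuts of $y$, and all sufficiently early cuts of $x$, are cuts of $z$ with the same markers. Thus $z$ gives a path from the component of $x$ to that of $y$. The other splice gives a path back, so the components coincide.

The path given by $z$ leads from a cut $s$ of $x$, with marker $w$, to a cut $t$ of $y$, with marker $w'$. Therefore $t-s\equiv\operatorname{ph}(w')-\operatorname{ph}(w)$, and $\Phi(x)=\Phi(y)$. ∎

**Lemma 8.3.** *The indicator $f$ of any level set of $\Phi$ has locally bounded variation on $M$.*

*Proof.* Fix $c_*>0$. Let $M_*=\{c>c_*\}$ and $\vartheta=e^{-\lambda c_*^2/2}$. Constants in this proof may depend on $c_*$. For $x\in M_*$, let $g_k(x)$ be the number of visits to $M_*$ at times between $0$ and $k$ inclusive. Almost surely $g_k\to\infty$ as $k\to\pm\infty$.

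With a large constant $C_2$ to be chosen, call $x$ *$\varepsilon$-good* if
$$\rho(T^kx)>C_2\varepsilon\vartheta^{g_k(x)}\qquad\text{for all }k\in\mathbb Z.$$
For fixed $g$, the sets $T^k\{x\in M_*:g_k(x)=g\}$, $k\ge0$, are disjoint. Indeed, for a point in such a set, $-k$ is the time of its $g$th visit to $M_*$ counted backward. The same argument applies to $k\le0$. By Lemma 2.1(c),
$$\mu\{x\in M_*\text{ not }\varepsilon\text{-good}\}\le2\sum_{g\ge1}\mu(\rho\le C_2\varepsilon\vartheta^g)\le CC_2\varepsilon.\tag{8.1}$$

Let $x,y\in M_*$ be good points on the same scatterer with $|x-y|\le\varepsilon$. Let $z$ be a chain with itinerary $[x,y]$. Apply (3.3) on $[a,0]$ and on $[0,b]$, and let $a\to-\infty$ and $b\to\infty$. This gives $Q_0^-(z,x)\ge0$ and $Q_1^-(z,y)\le0$.

Put $\xi=q_0^z-q_0^x$ and $\zeta=v_0^z-v_0^y$. The first inequality in (3.1) uses only the reflection at the common scatterer, so it applies to $z$ and $x$ at time $0$. We obtain
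$$\langle\xi,v_0^z-v_0^x\rangle\ge Q_0^-(z,x)+\kappa c_*|\xi|^2,\qquad Q_0(z,y)=\langle q_0^z-q_0^y,\zeta\rangle\le-\tau_*|\zeta|^2.$$
Subtracting gives $\kappa c_*|\xi|^2+\tau_*|\zeta|^2\le\varepsilon(|\xi|+|\zeta|)$. Hence
$$|\xi|+|\zeta|\le C\varepsilon,\qquad|Q_0^-(z,x)|+|Q_0(z,y)|\le C\varepsilon^2.$$

Now compare $z$ with $y$ at positive times and with $x$ at negative times. By (3.4), $E_k\le C\varepsilon^2\vartheta^{2g_k}$ for $k\ne0$. Thus $|\Delta c_k|\le C\varepsilon\vartheta^{g_k}$. For $k=0$ the same bound follows from the bounds on $\zeta$ and $E_{-1}$.

At the visits to $M_*$ we also get $|\Delta q_k|\le C\varepsilon\vartheta^{g_k}$. Applying (3.6) between consecutive visits gives $|\Delta\ell_k|\le C\varepsilon\vartheta^{g_k}$ for every $k$. These constants do not depend on $C_2$. So if $C_2$ is large, all $\rho_k(z)$ are positive.

The same holds for $[y,x]$. By Lemma 8.2, $f(x)=f(y)$ for almost every such pair. Since $\dim M=2m$, (8.1) gives
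$$\iint_{x,y\in M_*,\ |x-y|\le\varepsilon}|f(x)-f(y)|\,d\mu\,d\mu\le C\varepsilon^{2m+1}.$$
In local charts, the gradients of the mollifications of $f$ are therefore bounded in $L^1$. ∎

We use the De Giorgi–Federer theorem [AFP, Theorems 3.59 and 3.61].

> For a set of locally finite perimeter, the points at which it has neither density $0$ nor density $1$ form a countably rectifiable set of codimension one. The area measure of this set equals the perimeter measure.

Here "area" means $(2m-1)$-dimensional Hausdorff measure. Let $\mathcal S$ be the union of these essential boundaries over the level sets of $\Phi$. It is rectifiable and has finite area on compact subsets of $M$. Since $T$ permutes the level sets,
$$x\in\mathcal S\iff Tx\in\mathcal S\qquad\text{whenever }\ell(x)>0.\tag{8.2}$$

### The perimeter vanishes

Identify $T_xM$ with $v^\perp\oplus v^\perp$ by projecting the position variation to $v^\perp$. For tangent vectors $u=(\xi,\zeta)$, put
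$$Q(u)=\langle\xi,\zeta\rangle,\qquad\varpi(u,u')=\langle\zeta,\xi'\rangle-\langle\zeta',\xi\rangle.$$
The map $T$ preserves the symplectic form $\varpi$. Differentiating (3.1) and (3.3) along orbits without tangencies gives
$$Q(DTu)>Q(u)\ \text{ for }u\ne0,\qquad Q(DT^ku)\ge e^{\lambda\beta(0,k)}Q(u)\ \text{ for }Q(u)>0.\tag{8.3}$$

Every hyperplane of $T_xM$ equals $\ker\varpi(u,\cdot)$ for a *characteristic vector* $u$, which is unique up to scale. Call the hyperplane positive, null or negative according to the sign of $Q(u)$. The derivative $DT$ maps characteristic vectors to characteristic vectors.

The states whose line is tangent to a given scatterer, at a point $q+sv$ with normal $\nu$, locally form a $C^1$ hypersurface. It is the zero set of the minimum along the line of the signed distance to that scatterer. Its tangent hyperplane is therefore
$$\langle\nu,\xi+s\zeta\rangle=0.\tag{8.4}$$
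The characteristic vector is $(-s\nu,\nu)$, for which $Q=-s$. So **$\{\ell=0\}$ is covered by countably many negative hypersurfaces.**

Let $M_0$ be the compact set $\{c\ge e^{-2K}\}$.

**Lemma 8.4.** *On a positive $C^1$ hypersurface, area-almost every point visits $M_0$ at arbitrarily large times.*

*Proof.* Let $(\xi,\zeta)$ be characteristic at a point. Since $\langle\xi,\zeta\rangle>0$, some positive definite symmetric operator maps $\xi$ to $\zeta$. Its graph is Lagrangian and contains the characteristic vector, so it lies in the tangent hyperplane. The form $Q$ is positive definite on this graph.

Using parallel planes in a chart, foliate a small piece of the hypersurface by $m$-dimensional discs $W$ whose tangent spaces are close to this graph. Then $Q$ is uniformly positive definite on $TW$, and $\langle\Delta q_0,\Delta v_0\rangle>0$ for distinct points of $W$.

By (3.1), the map $x\mapsto q_n$ is injective on the points of $W$ with a given itinerary on $[0,n]$. For a vector tangent to $W$, (4.2) gives
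$$-\langle V\xi_n,\xi_0\rangle\ge\langle\dot v_0,\xi_0\rangle\ge C_W^{-1}|\xi_0|^2.$$
Hence $|V\xi_n|\ge C_W^{-1}|\xi_0|$. Since $|\det V|=D$, the Jacobian of $x\mapsto q_n$ on $W$ is at least $C_W^{-1}/D$. The area formula and (5.3) give
$$\operatorname{vol}_W(\Sigma>Kn)\le C_WZ_n[\Sigma>Kn]\le C_We^{-n}.$$
So almost every point of $W$ has $\Sigma\le Kn$ for all large $n$, and hence $R_k\le2K$ infinitely often. Fubini's theorem completes the proof. ∎

**Lemma 8.5.** *A rectifiable set $\mathcal S\subset M$ of locally finite area that satisfies (8.2) has area zero.*

*Proof.* We first show that its tangent hyperplane is negative almost everywhere. Let $\mathcal S^+$ be the part of $\mathcal S$ where it is positive or null.

Two rectifiable sets have the same tangent hyperplane almost everywhere on their intersection. So $\ell>0$ almost everywhere on $\mathcal S^+$. By (8.2) and (8.3), $T$ maps almost all of $\mathcal S^+$ into the positive part of $\mathcal S$. By induction, almost every point of $\mathcal S^+$ has no future tangency and remains in $\mathcal S^+$. By Lemma 8.4, it visits $M_0$ infinitely often.

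Suppose $\mathcal S^+$ has positive area. Then there is a set $Y\subset\mathcal S\cap M_0$ of positive area consisting of such points, with positive tangent hyperplanes. Let $F_j$ be the $j$th return map to $M_0$. It maps $Y$ injectively into $\mathcal S\cap M_0$.

The map $F_j$ preserves $\mu$, and it carries the conormal $\varpi(u,\cdot)$ to $\varpi(DF_ju,\cdot)$. Since $M_0$ is compact, the area Jacobian of $F_j$ on $Y$ is comparable to $|DF_ju|/|u|$, uniformly in $j$. By (8.3) this ratio tends to infinity. Fatou's lemma shows that the area of $F_j(Y)$ tends to infinity. This contradicts the finite area of $\mathcal S\cap M_0$. So $\mathcal S$ is negative almost everywhere.

Let $\iota(q,v)=(q,2c\nu(q)-v)$ be time reversal. It satisfies $\iota T\iota=T^{-1}$ and reverses $\varpi$. The set $\iota\mathcal S$ satisfies the hypotheses of the lemma, so it too is negative almost everywhere. On the other hand, the first inequality in (3.1) gives $Q(D\iota\,u)\ge-Q(u)$. So $\iota$ maps negative hyperplanes to positive ones. Hence $\mathcal S$ has area zero. ∎

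*Proof of Proposition 8.1.* By Lemma 8.5, $\Phi$ is almost everywhere constant on each connected component of $M$. So it has a single value $\Phi(B)$ over each scatterer $B$. If there is a flight of positive clearance from $B$ to $B'$, then $\Phi(B')$ is $\Phi(B)$ with its phase increased by $1$.

Suppose the first coordinate of $\Phi(B)$ is not constant. Take a closest pair of scatterers on which it differs. The shortest segment between them is normal to both. It meets no third scatterer, since that would produce a closer such pair. So it is a flight of positive clearance, which is a contradiction.

To compute the period, fix a scatterer $B$. By (8.4), the hypersurface of lines tangent to $B$ is transverse to the corresponding hypersurface for any other scatterer, because the two values of $s$ differ. It also projects submersively to the sphere of directions. So some line is tangent to $B$, is tangent to no other scatterer, and has both half-lines dense in the torus.

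Let $B^-$ and $B^+$ be the first scatterers this line enters on the two sides of the tangency. Moving the line slightly away from $B$ gives a flight $B^-\to B^+$. Moving it slightly into $B$ gives flights $B^-\to B\to B^+$. All three have positive clearance. Hence $1\equiv2\pmod{p_{\mathcal C}}$. ∎

## 9. Proofs of the theorems

### Exponential tails

Fix a marker $w$ with $\mu(\Lambda_w)>0$. By Proposition 8.1, almost every orbit stays in the component of $w$. For paths in this component, Proposition 7.2 and (7.3) give
$$\mu[\pi\pi']\asymp\mu[\pi]\,\mu[\pi'].\tag{9.1}$$

There are finitely many vertices. So, conditionally on any initial path, $w$ is reached within a bounded number of further edges with probability bounded below. Hence the paths of $k$ edges whose interior vertices avoid $w$ have total measure at most $C\theta^k$. In particular, almost every orbit visits $\Lambda_w$.

By Proposition 6.2, the sum of $\mu[\pi]e^{b|\pi|}$ over single edges $\pi$ is finite for some $b>0$. By (9.1), the paths of $k$ edges with duration greater than $n$ have total measure at most $C^ke^{-bn}$. Taking $k$ to be a small multiple of $n$, we find that the first-return time $R$ to $\Lambda_w$ satisfies
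$$\mu\{x\in\Lambda_w:R(x)>n\}\le C\theta^n.$$

So $(M,T,\mu)$ is isomorphic to the tower
$$\{(\mathbf a,l):\mathbf a\in\mathcal A^{\mathbb Z},\ 0\le l<|a_0|\}$$
over a Gibbs measure. Its heights have exponential tails and greatest common divisor $1$.

### Proof of Theorem A

Let $\hat T$ be the corresponding tower map over $\mathcal A^{\mathbb N}$. For $\vartheta<1$, let $|F|_\vartheta$ be the least $C\ge\sup|F|$ such that $|F(\mathbf a,l)-F(\mathbf a',l)|\le C\vartheta^j$ whenever the first $j\geq1$ letters agree. Young's theorem [Y2, Theorems 2 and 3] applies to such a tower.

> For every $\vartheta<1$ close enough to $1$ there are $C$ and $\theta_1<1$ such that $|\operatorname{Cov}(F,G\circ\hat T^n)|\le C\theta_1^n|F|_\vartheta\|G\|_\infty$.

Let $\|f\|_\eta,\|g\|_\eta\le1$. Write $x(\mathbf a)\in\Lambda_w$ for the point coded by $\mathbf a$, and define
$$f_k(\mathbf a,l)=f\big(T^{k+l}x(\mathbf a^*)\big).$$
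This is a function on the one-sided tower. By (7.2), for some $\vartheta=\vartheta(\eta)<1$,
$$\|f\circ T^k-f_k\|_\infty\le C\vartheta^k,\qquad|f_k|_\vartheta\le C\vartheta^{-k}.\tag{9.2}$$
The first bound holds because $x(\mathbf a)$ and $x(\mathbf a^*)$ have the same itinerary and cuts from time $0$ on. For the second, suppose $\mathbf a$ and $\mathbf a'$ share their first $j$ letters. Then the starred orbits have the same itinerary and cuts from time $-\infty$ up to a cut at time at least $l+j$.

Define $g_k$ in the same way. Then
$$|\operatorname{Cov}(f,g\circ T^n)|\le C\vartheta^k+|\operatorname{Cov}(f_k,g_k\circ\hat T^n)|\le C\vartheta^k+C\vartheta^{-k}\theta_1^n.$$
Taking $k$ to be a small multiple of $n$ proves exponential decay. Mixing and ergodicity follow because Hölder functions are dense in $L^2(\mu)$.

Now let $f$ be vector-valued with mean zero. By (9.2), the function $u=\sum_{k\geq0}(f\circ T^k-f_k)$ is bounded, and
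$$\bar f:=f-u+u\circ T=f_0+\sum_{k\ge0}(f_{k+1}-f_k\circ\hat T)$$
is a function on the one-sided tower with $|\bar f|_{\sqrt\vartheta}<\infty$. Its iterates under the transfer operator are uniformly bounded and decay exponentially in $L^1$. Hence they are summable in $L^2$.

Gordin's construction [Go] now writes $\bar f$ as a reverse martingale difference plus an $L^2$ coboundary. The invariance principle for stationary ergodic martingale differences [HH] gives the functional central limit theorem. The limiting variance in a direction $e$ vanishes only if $\langle e,\bar f\rangle$ is an $L^2$ coboundary for $\hat T$. ∎

### Proof of Theorem B

Choose representatives of the scatterers modulo $\mathcal L$. If $x$ lies on a representative, the next scatterer is a representative translated by some $\Psi(x)\in\mathcal L$. In finite horizon $\|\Psi\|_1<\infty$, where the norm is that of §1. By time reversal $\Psi$ has mean zero. The position at the $n$th collision differs from $\sum_{k<n}\Psi\circ T^k$ by a bounded amount.

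By ergodicity, the number of collisions up to time $t$ is almost surely asymptotic to $t/\int\tau_0\,d\mu$. Theorem A and a random time change give convergence to a Brownian motion.

Suppose the variance vanishes in a direction $e\ne0$. On the tower $\Psi$ depends only on $(a_0,l)$, so $\bar\Psi=\Psi$. Let $\Psi(a)$ be the total displacement along the loop $a\in\mathcal A$. Then there is a measurable function $h$ on $\mathcal A^{\mathbb N}$ with
$$\langle e,\Psi(a_0)\rangle=h(\sigma\mathbf a)-h(\mathbf a).$$
On each cylinder of length $k$, the functions $h$ and $h\circ\sigma^k$ differ by a constant. By martingale convergence, there are cylinders on which $h$ is arbitrarily close to a constant in conditional probability. By the Gibbs property, $\sigma^k$ maps the conditional measure on such a cylinder to a measure uniformly comparable to $\mathfrak m$. So $h$ is constant almost everywhere, and $\Psi(a)\in\mathcal L\cap e^\perp$ for every $a\in\mathcal A$.

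The group $\mathcal L\cap e^\perp$ has rank less than $d$, so it lies in a proper sublattice $\mathcal L'\subset\mathcal L$ of finite index. Consider the same scatterers on $\mathbb R^d/\mathcal L'$. The first-return map to the preimage of $\Lambda_w$ preserves each of the $[\mathcal L:\mathcal L']$ sheets. So this billiard is not ergodic, which contradicts Theorem A. ∎
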